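\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper, total={6in,8.5in}]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{constr}[subsubsection]{Construction}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}

\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\ob}{ob}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\hOh}{\widehat{\mathcal{O}}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BdR}{B_{\mathrm{dR}}^+}
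\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\proet}{\text{\normalfont pro\'et}}
\newcommand{\et}{\text{\normalfont \'et}}
\newcommand{\tate}[1]{\langle #1 \rangle}
\newcommand{\wt}[1]{\widetilde{#1}}

\title[Non-liftable rigid analytic spaces through functional equations]
{Non-liftable rigid analytic spaces \\ through functional equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct smooth, quasi-compact, separated rigid analytic spaces over $\mathbb{C}_p$ which do not lift to $\BdR/t^2$, and we deduce that the Hodge--Tate spectral sequence of a smooth rigid space need not degenerate. The examples are iterated blow-ups which encode systems of functional equations on the unit disc.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{SchSurvey}, Scholze attached to every smooth rigid space $X$ over a complete algebraically closed extension $C$ of $\QQ_p$ the \textit{Hodge--Tate spectral sequence}
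\begin{equation}\label{eq:HT}
E_2^{ij} = H^i(X, \Omega^j_X)(-j) \Longrightarrow H^{i+j}(X_{\proet}, \hOh).
\end{equation}
For proper $X$ it converges to $H^*_{\et}(X, \QQ_p) \otimes C$, and Bhatt, Morrow and Scholze proved that it degenerates \cite[Theorem 13.3]{BMS}. Their proof relies on properness.

A criterion which does not need properness comes from deformation theory, as in the work of Deligne and Illusie \cite{DI}. Let $B_n = \BdR/t^n$, an infinitesimal thickening of $B_1 = C$.

\begin{thm}[{Guo \cite[\S\S 7.2, 7.4]{Guo}}]\label{thm:guo}
A lift of a smooth rigid space to $B_2$ makes \eqref{eq:HT} degenerate at $E_2$. Every proper rigid space over $C$, smooth or not, lifts to $B_2$.
\end{thm}

The second assertion rests on the spreading out theorem of Conrad and Gabber, see \cite[\S 13]{BMS}. A lift to $B_2$ is also one of the choices on which the $p$-adic Simpson correspondence depends \cite{Heuer, Bhatt}. Apart from proper spaces, lifts exist for smooth affinoids, for spaces defined over a discretely valued field with perfect residue field, and for everything \'etale over one of these. To our knowledge, it has been an open problem whether every smooth rigid space lifts to $B_2$, and whether \eqref{eq:HT} always degenerates. We show that both answers are negative, even for quasi-compact spaces with good reduction.

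\begin{thm*}[see Theorem \ref{thm:main}]
There exist connected, quasi-compact, separated rigid spaces $X_1, X_2, \ldots$ and $Y$ over $C$, all with smooth formal models, such that:
\begin{enumerate}[(a)]
\item $X_k$ lifts to $B_k$ but not to $B_{k+1}$; in particular $X_1$ does not lift to $\BdR/t^2$,
\item the differential $d_2 \colon H^0(Y, \Omega^1_Y)(-1) \to H^2(Y, \Oh_Y)$ of \eqref{eq:HT} is non-zero.
\end{enumerate}
Each of these spaces is open in a smooth partially proper rigid space.
\end{thm*}

It follows that $X_1$ cannot be spread out, and that it is not open in any proper rigid space. For the latter phenomenon there is a much smaller example: in Appendix \ref{section:app} we give a smooth surface without a compactification over an arbitrary non-archimedean field. This answers a question of Colmez and Nizio\l{}, see \S\ref{ss:cn}.

The obstruction has a simple origin. A primitive $p^r$-th root of unity $\zeta_r \in C$ lifts to a unique root of unity in $B_2$, and the norm of this lift grows like $p^r$. So the series $\sum_r p^r\zeta_r x^r$ converges on the closed unit disc, while its natural lift does not. We write down finitely many functional equations which this series satisfies and which leave no choice but the natural lift. Then we build a smooth space whose lifts are forced to solve the same equations. Its basic piece is the generic fiber of the formal projective space $\widehat{\PP}^3$ with one closed point removed. This piece contains a disc as a closed subspace. Yet the boundary of its special fiber is so small that $H^0(\Oh)$ and $H^1(\Oh)$ are those of the compactification $\PP^3$.

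Recording equations by blow-ups is a known method for projective varieties, used by Vakil \cite{Vakil}, Liedtke--Satriano \cite{LS} and Achinger--Zdanowicz \cite{AZ}. In \S\ref{ss:earlier} we compare our construction with these and other earlier examples.

\subsection{Notation}\label{ss:notation}
A rigid space is an adic space locally of finite type over a non-archimedean field. Unless stated otherwise this field is $C$. We write $\DD$ for the closed unit disc and $\TT_X$ for the tangent sheaf. Intersections of closed subspaces are scheme-theoretic. A restricted power series is \textit{overconvergent} if it converges on a polydisc of some radius $>1$.

We fix primitive $p^r$-th roots of unity $\zeta_r \in C$ with $\zeta_0 = 1$ and $\zeta_{r+1}^p = \zeta_r$, and we use them to trivialize Tate twists. Put $\varepsilon = (\zeta_0, \zeta_1, \ldots) \in \Oh_C^\flat$. Then $t = \log[\varepsilon]$ generates the maximal ideal of $\BdR$. The ring $B_n = \BdR/t^n$ is a Banach $\QQ_p$-algebra whose unit ball is the image of $\Ainf$, see \cite{Fontaine}. \textit{Reduction} always means reduction modulo $t$ when applied to an object over $B_n$.

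\section{Preliminaries}

This section collects standard facts in the form in which we use them. We include proofs where they are short.

\subsection{Lifts of rigid spaces}

\begin{definition}
A \textit{lift} of a rigid space $X$ to $B_n$ is an adic space $\wt{X}$, flat and locally of finite type over $\Spa(B_n, B_n^\circ)$, together with an identification of its reduction with $X$.
\end{definition}

The spaces $\wt{X}$ and $X$ have the same points, so every open $V \subset X$ inherits a lift $\wt{V} \subset \wt{X}$. A function on $\wt{X}$ lies in $\Oh^+$ if and only if its reduction does. Any $a$ such functions define a morphism to the unit polydisc over $B_n$, and hence can be substituted into an element of $B_n\tate{T_1, \ldots, T_a}$. In particular, lifts to $B_n$ of restricted power series over $\Oh_C$ can be composed with each other.

\begin{lemma}\label{lemma:functions}
Let $\wt{X}$ be a lift of $X$ to $B_n$.
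\begin{enumerate}[(a)]
\item If $H^1(X, \Oh_X) = 0$, then $\Oh(\wt{X}) \to \Oh(X)$ is surjective.
\item Let $\wt{y}_1, \ldots, \wt{y}_a \in \Oh^+(\wt{X})$ have reductions $y_1, \ldots, y_a$. If the map $C\tate{T_1, \ldots, T_a} \to \Oh(X)$ given by $T_i \mapsto y_i$ is injective (resp.\ bijective), then so is the map $B_n\tate{T_1, \ldots, T_a} \to \Oh(\wt{X})$ given by $T_i \mapsto \wt{y}_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
By flatness, $t^j\Oh_{\wt{X}}/t^{j+1}\Oh_{\wt{X}} \simeq \Oh_X$ for $0 \le j < n$. In case (a) this gives $H^1(X, t\Oh_{\wt{X}}) = 0$, which suffices. For (b), filter the source by powers of $t$ and the target by the subgroups $H^0(X, t^j\Oh_{\wt{X}})$. Each graded piece of the source is $C\tate{T_1, \ldots, T_a}$, each graded piece of the target is a subspace of $\Oh(X)$, and the map between them is $T_i \mapsto y_i$. So all graded maps are injective (resp.\ bijective).
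\end{proof}

Applying (b) to the disc, we see that the set
\[
G_n = \{ \phi \in B_n\tate{T} : \phi \equiv T \bmod t \}
\]
is a group under composition.

\begin{lemma}\label{lemma:divisors}
Let $\wt{X}$ be a lift to $B_n$ of a smooth rigid space $X$.
\begin{enumerate}[(a)]
\item Let $D \subset X$ be a smooth divisor with $H^1(D, \Oh_D(D)) = 0$. Then there is a closed subspace $\wt{D} \subset \wt{X}$ which is locally cut out by a lift of an equation of $D$. It is a lift of $D$.
\item If $D$ and $E$ are two such divisors and they meet transversally, then $\wt{D} \cap \wt{E}$ is a lift of $D \cap E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\wt{D}$ has been found modulo $t^j$, where $1 \le j < n$. Locally it extends modulo $t^{j+1}$, by lifting its equation. Two equations $h$ and $h + t^j h'$ generate the same ideal modulo $t^{j+1}$ exactly when $h'$ vanishes on $D$. Thus the local extensions form a torsor under the normal sheaf $\Oh_D(D)$, and by assumption this torsor has a global section. Both flatness claims follow from the local criterion: the quotient of a flat $B_n$-algebra by an element whose reduction is a non-zero-divisor is flat over $B_n$.
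\end{proof}

\subsection{Blow-ups}
For blow-ups of rigid spaces we refer to \cite{Conrad}. Part (b) below is a formal property of Rees algebras. The other parts reduce to the same statements for schemes, because a smooth pair is locally \'etale over an affine space with a linear subspace.

\begin{prop}\label{prop:blowup}
Let $W$ be a smooth rigid space and $Z \subset W$ a smooth closed subspace of codimension at least $2$. Let $\pi \colon W' \to W$ be the blow-up along $Z$ and $E$ its exceptional divisor.
\begin{enumerate}[(a)]
\item $W'$ is smooth, $E \to Z$ is a projective bundle, and
\[
R\pi_*\Oh_{W'} = \Oh_W, \qquad R\pi_*\Oh_E = \Oh_Z, \qquad R\pi_*\Oh_E(E) = 0.
\]
\item The strict transform of a closed subspace $V \subset W$ is the blow-up of $V$ along $V \cap Z$, and it meets $E$ in the exceptional divisor of that blow-up.
\item If a smooth divisor $H \subset W$ is transversal to $Z$, then $\pi^{-1}(H)$ is the blow-up of $H$ along $H \cap Z$, and it is transversal to $E$.
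\end{enumerate}
Moreover, for smooth adic spaces over $B_n$ and for smooth formal schemes over $\Oh_C$, the blow-up along a center which is smooth over the base is again smooth, and it commutes with base change to $C$.
\end{prop}

\subsection{The obstruction class and the Hodge--Tate differential}
For a smooth rigid space $Y$, the sequence \eqref{eq:HT} is the Leray spectral sequence of $\nu \colon Y_{\proet} \to Y_{\et}$, combined with the following result. Recall that coherent sheaves have the same analytic and \'etale cohomology.

\begin{prop}[{\cite[Proposition 3.23, Lemma 3.24]{SchSurvey}}]\label{prop:scholze}
There are $\Oh_Y$-linear isomorphisms $\Omega^j_Y \simeq R^j\nu_*\hOh(j)$ for $j \ge 0$. For $j = 1$ and a unit $h$, the form $d\log h$ corresponds to the image under $\ZZ_p(1) \to \hOh(1)$ of the Kummer torsor of compatible $p$-power roots of $h$.
\end{prop}

\begin{constr}\label{constr:ob}
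Let $X$ be smooth, quasi-compact and separated. Cover it by finitely many affinoids $U_\alpha$, each with a map to a torus which is a composite of rational embeddings and finite \'etale maps. Lifting these \'etale maps, we get smooth lifts $\wt{U}_\alpha$ to $B_2$. By smoothness, over each affinoid $U_\alpha \cap U_\beta$ there is an isomorphism of lifts $\phi_{\alpha\beta}$ from $\wt{U}_\beta$ to $\wt{U}_\alpha$. The automorphisms of a lift act on functions by $1 + t\partial$, for vector fields $\partial$. Hence the composites $\phi_{\alpha\beta}\phi_{\beta\gamma}\phi_{\alpha\gamma}^{-1}$ define a \v{C}ech cocycle $(o_{\alpha\beta\gamma})$, with class
\[
\ob(X) \in H^2(X, \TT_X).
\]
If $\ob(X) = 0$, we can correct the $\phi_{\alpha\beta}$ and glue the $\wt{U}_\alpha$ to a lift of $X$ to $B_2$.
\end{constr}

The next proposition is the analogue of a result in \cite{DI}. Its proof uses the Higgs--Tate torsor of Abbes and Gros \cite[II.10]{AGT}; compare \cite[Proposition 2.15]{Heuer}.

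\begin{prop}\label{prop:d2}
Let $X$ be as above and let $f \colon Y \to X$ be a morphism with $Y$ smooth. Let $\lambda \in H^0(Y, f^*\Omega^1_X)$ have image $\omega \in H^0(Y, \Omega^1_Y)$. Then
\[
d_2(\omega) = \pm\langle f^*\ob(X), \lambda \rangle \in H^2(Y, \Oh_Y).
\]
\end{prop}
\begin{proof}
On $Y_{\proet}$ consider the period sheaf $\mathbb{B}_2 = \mathbb{B}^+_{\mathrm{dR}}/t^2$, an extension of $\hOh$ by $t\hOh \simeq \hOh$ \cite[\S 6]{SchHodge}. Put $Y_\alpha = f^{-1}(U_\alpha)$. For an affinoid perfectoid $W$ in the pro-\'etale site of $Y_\alpha$, let $\mathcal{P}_\alpha(W)$ be the set of continuous $B_2$-algebra maps $\Oh(\wt{U}_\alpha) \to \mathbb{B}_2(W)$ which lift $\Oh(U_\alpha) \to \hOh(W)$. Since $\wt{U}_\alpha$ is \'etale over a torus, giving such a map amounts to lifting the images of the torus coordinates $T_i$. So $\mathcal{P}_\alpha$ is a torsor under $f^*\TT_X \otimes \hOh$. Let $\mathcal{Q}_\alpha$ be the $\hOh$-torsor obtained by pushing it out along $\lambda$.

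We claim that the class of $\mathcal{Q}_\alpha$ in $H^0(Y_\alpha, R^1\nu_*\hOh)$ is $\omega$. Both sides are $\Oh(Y_\alpha)$-linear in $\lambda|_{Y_\alpha}$, so we may take $\lambda = d\log T_i$. Then $\mathcal{Q}_\alpha$ is the sheaf of lifts of $T_i$ to $\mathbb{B}_2$, on which $h \in \hOh$ acts as multiplication by $1 + th$. A compatible system $T_i^\flat$ of $p$-power roots of $T_i$ gives the lift $[T_i^\flat]$. As $[\varepsilon] = 1 + t$ in $B_2$, this identifies $\mathcal{Q}_\alpha$ with the pushout of the Kummer torsor. The claim now follows from Proposition \ref{prop:scholze}.

The $\phi_{\alpha\beta}$ induce isomorphisms $\mathcal{Q}_\beta \to \mathcal{Q}_\alpha$ on overlaps, which satisfy the cocycle condition up to translation by $\langle f^*o_{\alpha\beta\gamma}, \lambda \rangle$. This cocycle therefore represents the gerbe of $\hOh$-torsors with local class $\omega$. Up to sign, the class of that gerbe is $d_2(\omega)$ \cite[V.3.2]{Giraud}.
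\end{proof}

\section{Non-liftable spaces through functional equations}

Here we prove the theorem from the introduction. The notation of \S\ref{ss:notation} remains in force.

\subsection{Statement of the main theorem}

\begin{thm}\label{thm:main}
There exist connected, quasi-compact, separated rigid spaces $X_k$ (for $k \ge 1$) and $Y$ over $C$, each of which has a smooth formal model and is open in a smooth partially proper rigid space, such that:
\begin{enumerate}[(a)]
\item $X_k$ lifts to $B_n$ if and only if $n \le k$,
\item there is a form $\omega \in H^0(Y, \Omega^1_Y)$ with $d_2(\omega) \ne 0$ in $H^2(Y, \Oh_Y)$.
\end{enumerate}
\end{thm}

We deduce this from a general result, which says that lifting smooth rigid spaces is at least as hard as lifting solutions of functional equations.

\begin{definition}
An \textit{equational structure} $\Sigma$ consists of finitely many operations and finitely many axioms. An \textit{operation} of arity $a \ge 0$ is a symbol $f$ together with a series in $\Oh_C\tate{T_1, \ldots, T_a}$, also denoted by $f$. A \textit{term} is a formal expression built from variables and operation symbols. It has a value, which is the power series obtained by composition. An \textit{axiom} is a pair of terms with the same value.

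A \textit{lift} of $\Sigma$ to $B_n$ assigns to each operation $f$ a series $\wt{f} \in B_n\tate{T_1, \ldots, T_a}$ with reduction $f$, so that the two sides of each axiom still have the same value. We call $\Sigma$ \textit{overconvergent} if all its operations are.
\end{definition}

\begin{thm}\label{thm:realization}
For every equational structure $\Sigma$ there is a connected, quasi-compact, separated rigid space $X_\Sigma$ with a smooth formal model such that, for all $n \ge 1$, the space $X_\Sigma$ lifts to $B_n$ if and only if $\Sigma$ does. If $\Sigma$ is overconvergent, then $X_\Sigma$ is open in a smooth partially proper rigid space.
\end{thm}

In \S\ref{ss:equations} we exhibit structures which do not lift (Proposition \ref{prop:sigma}). Theorem \ref{thm:realization} takes two steps: we bring the equations into a normal form (Proposition \ref{prop:network}), and we realize that normal form by a configuration of divisors (Proposition \ref{prop:space}). The main theorem is proved in \S\ref{ss:proof}.

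\subsection{Equations without a lift}\label{ss:equations}

\begin{constr}\label{constr:sigma}
Fix $k \ge 1$ and put $\rho = p^k$ and $c_r = \rho^r\zeta_r$ for $r \ge 0$. The operations of the structure $\Sigma_k$ are $0$, $1$, addition, multiplication, the series
\[
g_j(x) = \sum_{r \ge 0} c_r^{\,j} x^r \qquad (1 \le j \le p),
\]
and the series
\[
h_j^+(x, w) = \sum_{r > l \ge 0} c_r^{\,j} c_l\, x^{r-l-1} w^l, \qquad
h_j^-(y, w) = \sum_{l > r \ge 0} c_r^{\,j} c_l\, y^{l-r-1} w^r \qquad (1 \le j < p).
\]
The axioms are those of a commutative semiring, together with
\begin{align}
g_j(x)\, g_1(y) &= g_{j+1}(xy) + x\, h_j^+(x, xy) + y\, h_j^-(y, xy) \qquad (1 \le j < p), \label{eq:diag} \\
g_p(x) &= 1 + \rho^p x\, g_1(\rho^{p-1} x). \label{eq:shift}
\end{align}
Here a positive integer stands for the term $1 + \cdots + 1$.

Identity \eqref{eq:diag} holds because it sorts the monomials $x^r y^l$ on the left according to whether $r = l$, $r > l$ or $r < l$. Identity \eqref{eq:shift} says that $c_0^p = 1$ and $c_{r+1}^p = \rho^{p + (p-1)r} c_r$, which follows from $\zeta_{r+1}^p = \zeta_r$. In each of the series $g_j$ and $h_j^\pm$, the coefficients in degree $d$ are divisible by $p^d$. So $\Sigma_k$ is an overconvergent equational structure.
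\end{constr}

\begin{prop}\label{prop:sigma}
The structure $\Sigma_k$ lifts to $B_n$ if and only if $n \le k$.
\end{prop}

A lift may deform addition and multiplication, so we first undo this by a change of coordinate. The group $G_n$ acts on the lifts of any structure, by sending $\wt{f}$ to $\phi \circ \wt{f} \circ (\phi^{-1}, \ldots, \phi^{-1})$. The next proof contains a convergent form of Lazard's lemma on symmetric cocycles \cite{Lazard}.

\begin{lemma}\label{lemma:ring}
Every lift of $\Sigma_k$ to $B_n$ is $G_n$-conjugate to one in which $0$, $1$, addition and multiplication are the usual ones.
\end{lemma}
\begin{proof}
Suppose that the lifted addition is $x + y + t^j\gamma(x, y)$ modulo $t^{j+1}$, with $1 \le j < n$ and $\gamma \in C\tate{x, y}$. Associativity gives
\[
\gamma(x, y) + \gamma(x + y, z) = \gamma(y, z) + \gamma(x, y + z).
\]
Setting $y = z = 0$ shows that $\gamma(x, 0) = \gamma(0, 0)$. Let $\ell = \sum_d \ell_d x^d \in C[[x]]$ be defined by $\ell(0) = -\gamma(0, 0)$ and $\ell'(x) = (\partial_y\gamma)(x, 0)$. Differentiating the identity in $z$ at $z = 0$ gives $\partial_y\gamma(x, y) = \ell'(x + y) - \ell'(y)$. Hence
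\[
\gamma(x, y) = \ell(x + y) - \ell(x) - \ell(y).
\]
For $0 < i < d$, the number $\binom{d}{i}\ell_d$ is thus a coefficient of $\gamma$ in degree $d$. For each $d \ge 2$, one of these binomial coefficients is not divisible by $p^2$: take $i = d/p$ if $d$ is a power of $p$, and otherwise take for $i$ the largest power of $p$ dividing $d$. Therefore $\ell_d \to 0$, that is, $\ell \in C\tate{x}$. Choose a lift $\wt{\ell} \in B_n\tate{x}$. Conjugation by $x - t^j\wt{\ell}(x)$ makes the addition equal to $x + y$ modulo $t^{j+1}$. By induction on $j$ we may assume that it is exactly $x + y$.

By distributivity, the lifted multiplication is now additive in each variable. As $B_n$ is a $\QQ$-algebra, it equals $\kappa xy$ for some $\kappa \in 1 + tB_n$. Conjugation by $\kappa x$ turns it into $xy$ and preserves the addition. The neutral elements must then be $0$ and $1$.
\end{proof}

\begin{lemma}\label{lemma:roots}
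There is a unique root of unity $\wt{\zeta}_r \in B_n$ with reduction $\zeta_r$. The sequence $p^{kr}\wt{\zeta}_r$ tends to $0$ in $B_n$ if and only if $n \le k$.
\end{lemma}
\begin{proof}
Uniqueness holds since $1 + tB_n$ is torsion-free. As $[\varepsilon] = \exp(t)$, we have
\[
\wt{\zeta}_r = [\varepsilon^{1/p^r}] \exp(-t/p^r).
\]
The first factor is a unit of $\Ainf$, so multiplication by it is an isometry of $B_n$. It remains to consider
\[
p^{kr}\exp(-t/p^r) = \sum_{j=0}^{n-1} \frac{(-1)^j}{j!}\, p^{(k-j)r}\, t^j.
\]
The elements $1, t, \ldots, t^{n-1}$ are linearly independent over $\QQ_p$. So this sequence tends to $0$ if and only if each coefficient does, which means that $n - 1 < k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sigma}]
If $n \le k$, then $\wt{c}_r = \rho^r\wt{\zeta}_r$ tends to $0$. The formulas of Construction \ref{constr:sigma}, with $\wt{c}_r$ in place of $c_r$, then define restricted power series over $B_n$ which satisfy the axioms.

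Conversely, take a lift to $B_n$, normalized as in Lemma \ref{lemma:ring}. Write $\wt{g}_1 = \sum_r b_r x^r$, so that $b_r \to 0$. The last two summands of \eqref{eq:diag} contain no monomial of the form $x^r y^r$, whatever the lifts of $h_j^\pm$ are. Comparing the coefficients of these monomials, we get $\wt{g}_j = \sum_r b_r^{\,j} x^r$ by induction on $j$. Now \eqref{eq:shift} shows that the elements $\eta_r = \rho^{-r} b_r$ satisfy $\eta_0^p = 1$ and $\eta_{r+1}^p = \eta_r$. Thus $\eta_r$ is a root of unity with reduction $\zeta_r$, and $b_r = p^{kr}\wt{\zeta}_r$. Lemma \ref{lemma:roots} gives $n \le k$.
\end{proof}

\subsection{From equations to networks}
In the geometric realization, every variable will have its own coordinate, and different occurrences of an operation will be lifted independently. We now rewrite $\Sigma$ in a form which is insensitive to this.

\begin{definition}
A \textit{network} consists of integers $s, m \ge 1$ and the following data:
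\begin{enumerate}[(i)]
\item a finite set of \textit{gates}, where each gate $e$ carries a tuple $(i_0; i_1, \ldots, i_a)$ of distinct indices in $\{1, \ldots, m\}$ and a series $f_e \in \Oh_C\tate{T_1, \ldots, T_a}$, with $a \ge 0$ depending on $e$,
\item a finite set of \textit{tests}, where each test $u$ carries \textit{entries} $u_1, \ldots, u_m \in \Oh_C\tate{z_1, \ldots, z_s}$,
\item a set of pairs $(u, e)$, called \textit{incident}, each of which satisfies
\begin{equation}\label{eq:incidence}
u_{i_0} = f_e(u_{i_1}, \ldots, u_{i_a}).
\end{equation}
\end{enumerate}
A \textit{lift} of the network to $B_n$ is a choice of restricted power series $\wt{f}_e$ and $\wt{u}_i$ over $B_n$, with reductions $f_e$ and $u_i$, which satisfy \eqref{eq:incidence} for all incident pairs. The network is \textit{overconvergent} if all $f_e$ and $u_i$ are.
\end{definition}

\begin{prop}\label{prop:network}
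For every equational structure $\Sigma$ there is a network which, for all $n$, lifts to $B_n$ if and only if $\Sigma$ does. It is overconvergent if $\Sigma$ is.
\end{prop}
\begin{proof}
Choose $s \ge 1$ so that all arities are at most $s$ and the axioms involve only the variables $z_1, \ldots, z_s$. Let $\Theta$ be a finite set of terms in these variables which is closed under taking subterms and contains $z_1, \ldots, z_s$, the term $f(z_1, \ldots, z_a)$ for each operation $f$, and both sides of each axiom. Put $m = 3(s+1)|\Theta|$.

For each operation $f$ of arity $a$ and each tuple of $a + 1$ distinct indices, we take a gate with series $f$, called an \textit{$f$-gate}. For each pair $(i; j)$ of distinct indices, we also take a \textit{copy gate} with series $T$. The tests are indexed by the tuples $(\tau_1, \ldots, \tau_m) \in \Theta^m$, and their entries are the values of the $\tau_i$. Such a test is incident
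\begin{itemize}
\item to the $f$-gate on $(i_0; i_1, \ldots, i_a)$ if $\tau_{i_0}$ is the term $f(\tau_{i_1}, \ldots, \tau_{i_a})$,
\item to the copy gate on $(i; j)$ if $\tau_i$ and $\tau_j$ are the same term or the two sides of an axiom.
\end{itemize}
A composite of overconvergent series over $\Oh_C$ is overconvergent, which proves the last assertion. A lift of $\Sigma$ gives a lift of the network, by evaluating terms.

Conversely, suppose that the network has been lifted. By Lemma \ref{lemma:functions}(b), substituting lifts of distinct variables $z_i$ into a power series over $B_n$ is an injective operation. We use this in each of the three steps below.

\textit{Step 1.} Let $\phi_{ij} \in G_n$ be the lift of the copy gate on $(i; j)$, and put $\phi_{ii} = T$. The lifted entries $v_i$ of the test $(z_1, \ldots, z_1)$ satisfy $v_i = \phi_{ij}(v_j)$ for all $i, j$. Hence $\phi_{ij} \circ \phi_{jl} = \phi_{il}$. For any $\psi_1, \ldots, \psi_m \in G_n$, we get another lift of the network on replacing
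\[
\wt{u}_i \ \text{ by } \ \psi_i(\wt{u}_i), \qquad \wt{f}_e \ \text{ by } \ \psi_{i_0} \circ \wt{f}_e \circ (\psi_{i_1}^{-1}, \ldots, \psi_{i_a}^{-1}).
\]
Taking $\psi_i = \phi_{1i}$, we may assume that all copy gates are lifted by $T$. Then:
\begin{itemize}
\item[$(*)$] within one test, two positions which hold the same term, or the two sides of an axiom, have the same lifted entry.
\end{itemize}

\textit{Step 2.} Let $e$ and $e'$ be $f$-gates on disjoint sets of indices. Choose a test which holds $(f(z_1, \ldots, z_a); z_1, \ldots, z_a)$ on the indices of $e$ and also on those of $e'$. By $(*)$, we get $\wt{f}_e(v_1, \ldots, v_a) = \wt{f}_{e'}(v_1, \ldots, v_a)$ for certain lifts $v_i$ of $z_i$. So $\wt{f}_e = \wt{f}_{e'}$. As $m \ge 3(s+1)$, any two $f$-gates are disjoint from a third one. Hence all $f$-gates have the same lift, which we call $\wt{f}$.

\textit{Step 3.} Choose a test in which each element of $\Theta$ occurs at least $s + 1$ times. For $\sigma \in \Theta$, let $[\sigma]$ be the corresponding lifted entry, which is well defined by $(*)$. If $\sigma = f(\sigma_1, \ldots, \sigma_a)$, then $\sigma, \sigma_1, \ldots, \sigma_a$ can be found at distinct positions, so $[\sigma] = \wt{f}([\sigma_1], \ldots, [\sigma_a])$. By induction,
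\[
[\sigma] = \wt{\sigma}([z_1], \ldots, [z_s]),
\]
where $\wt{\sigma}$ is the value of $\sigma$ computed with the series $\wt{f}$. If $\sigma$ and $\tau$ are the two sides of an axiom, then $[\sigma] = [\tau]$ by $(*)$, and therefore $\wt{\sigma} = \wt{\tau}$. So the $\wt{f}$ form a lift of $\Sigma$.
\end{proof}

\subsection{From networks to rigid spaces}
Remove the closed point $[0:0:0:1]$ from the formal projective space $\widehat{\PP}^3_{\Oh_C}$, and let $F$ be the generic fiber. In homogeneous coordinates,
\[
F = \{\, |w_3| \le \max(|w_0|, |w_1|, |w_2|) \,\} \subset \PP^3.
\]
It is covered by the three standard charts $F_i \simeq \DD^3$, for $i = 0, 1, 2$, on which $|w_i|$ is maximal. The equations $w_1 = w_2 = 0$ cut out a closed subspace of $F$ which lies in $F_0$. We identify it with $\DD$ by means of the function $w_3/w_0 \in \Oh^+(F_0)$.

\begin{lemma}\label{lemma:F}
For every rigid space $W$, the map $H^i(W, \Oh) \to H^i(W \times F, \Oh)$ is bijective for $i = 0, 1$.
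\end{lemma}
\begin{proof}
By the Leray spectral sequence we may assume that $W$ is affinoid, with ring of functions $A$. Consider the \v{C}ech complex of the cover by the $W \times F_i$. It is the completed direct sum of complexes $A \otimes K_{\mathbf{d}}$, indexed by the Laurent monomials $w^{\mathbf{d}}$ of degree $0$ with $d_3 \ge 0$. The complex $K_{\mathbf{d}}$ has one copy of $\ZZ$ for each non-empty $J \subset \{0, 1, 2\}$ which contains $N = \{ i : d_i < 0 \}$.

If $N$ is empty, then $\mathbf{d} = 0$ and $K_{\mathbf{d}}$ is homotopy equivalent to $\ZZ$ in degree $0$. If $N = \{0, 1, 2\}$, then $K_{\mathbf{d}}$ is concentrated in degree $2$. In the other cases it is contractible. The homotopies have integer coefficients, so they extend to the completed sum. Thus $H^0 = A$ and $H^1 = 0$.
\end{proof}

\begin{constr}\label{constr:space}
Fix a network. On $F^{s+m}$, name the functions $w_3/w_0$ of the successive factors $z_1, \ldots, z_s, x_1, \ldots, x_m$. We call them the \textit{coordinates}. Each is defined where the corresponding component lies in $F_0$.

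For a test $u$, let $Z_u \subset \DD^{s+m} \subset F^{s+m}$ be the graph given by $x_i = u_i(z)$ for all $i$. For a gate $e$ on $(i_0; i_1, \ldots, i_a)$, let $S_e \subset F^{s+m}$ be the subspace where the components belonging to $x_{i_0}, \ldots, x_{i_a}$ lie in $\DD$ and satisfy $x_{i_0} = f_e(x_{i_1}, \ldots, x_{i_a})$. The other components are unrestricted. These are smooth closed subspaces of codimension at least $2$, with
\[
Z_u \simeq \DD^s, \qquad S_e \simeq \DD^a \times F^{s+m-a-1}.
\]
If $(u, e)$ is incident, then $Z_u \subset S_e$.

An extra factor removes all other intersections. Let $P$ be a projective space with one coordinate point $q_u$ for each test, one coordinate point $q_e$ for each gate, and one coordinate point $q_{u,e}$ for each incident pair. For a test $u$, let $P_u \subset P$ be the span of $q_u$ and the points $q_{u,e}$. For a gate $e$, let $P_e$ be the span of $q_e$ and the points $q_{u,e}$. In
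\[
M = F^{s+m} \times P
\]
the subspaces $Z_u \times P_u$ are pairwise disjoint, and so are the subspaces $S_e \times P_e$. The intersection of $Z_u \times P_u$ and $S_e \times P_e$ is $Z_u \times \{q_{u,e}\}$ if $(u, e)$ is incident, and is empty otherwise.

Let $M' \to M$ be the blow-up along $\bigsqcup_e S_e \times P_e$, with exceptional divisors $E'_e$. By Proposition \ref{prop:blowup}(b), the strict transform of $Z_u \times P_u$ is $Z'_u = Z_u \times P'_u$, where $P'_u$ is the blow-up of $P_u$ at the points $q_{u,e}$. For an incident pair,
\[
Z'_u \cap E'_e \simeq Z_u \times \PP^{\dim P_u - 1}
\]
is a smooth divisor in $Z'_u$. Thus the $Z'_u$ are smooth, pairwise disjoint, and transversal to every $E'_e$.

Finally, let $X \to M'$ be the blow-up along $\bigsqcup_u Z'_u$. We write $D_u \subset X$ for its exceptional divisors and $E_e \subset X$ for the preimage of $E'_e$. For a coordinate $y$, let $V_y \subset X$ be the preimage of $F_0$ under the projection to the factor belonging to $y$, so that $y \in \Oh^+(V_y)$.
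\end{constr}

The space $X$ is smooth, connected, quasi-compact and separated. All the series involved have coefficients in $\Oh_C$, so the same construction with formal schemes gives a smooth formal model of $X$.

\begin{lemma}\label{lemma:properties}
The divisors $D_u$ and $E_e$ are smooth, and the following hold.
\begin{enumerate}[(i)]
\item $H^1(V_y, \Oh) = 0$ for every coordinate $y$.
\item $H^1(D_u, \Oh_{D_u}(D_u)) = 0$ and $H^1(E_e, \Oh_{E_e}(E_e)) = 0$.
\item $D_u$ lies in every $V_y$. We have $\Oh(D_u) = C\tate{z_1, \ldots, z_s}$, and $x_i = u_i(z)$ on $D_u$.
\item If $e$ is a gate on $(i_0; i_1, \ldots, i_a)$, then $E_e$ lies in $V_y$ for $y = x_{i_0}, \ldots, x_{i_a}$. We have $\Oh(E_e) = C\tate{x_{i_1}, \ldots, x_{i_a}}$, and $x_{i_0} = f_e(x_{i_1}, \ldots, x_{i_a})$ on $E_e$.
\item If $(u, e)$ is incident, then $D_u$ and $E_e$ meet transversally and $\Oh(D_u \cap E_e) = C\tate{z_1, \ldots, z_s}$.
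\end{enumerate}
\end{lemma}
\begin{proof}
We use Proposition \ref{prop:blowup} throughout. The space $V_y$ arises from $\DD^3 \times F^{s+m-1} \times P$ by two blow-ups along smooth centers, so (i) follows from Lemma \ref{lemma:F}.

The exceptional divisor $D_u$ is a projective bundle over $Z_u \times P'_u$. This gives (iii) and the first half of (ii).

By transversality, $E_e$ is the blow-up of $E'_e$ along a smooth center, and $\Oh_{E_e}(E_e)$ is the pullback of $\Oh_{E'_e}(E'_e)$. The latter sheaf has no cohomology, so the projection formula gives the second half of (ii). Furthermore, $E'_e$ is a projective bundle over $S_e \times P_e$. Hence $\Oh(E_e) = \Oh(S_e)$, and this equals $\Oh(\DD^a)$ by Lemma \ref{lemma:F}. This proves (iv).

In (v), transversality is Proposition \ref{prop:blowup}(c), and $D_u \cap E_e$ is a projective bundle over $Z_u \times \PP^{\dim P_u - 1}$.
\end{proof}

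\begin{prop}\label{prop:space}
The space $X$ lifts to $B_n$ if and only if the network does.
\end{prop}
\begin{proof}
The spaces $F$ and $P$ are defined over $\QQ_p$, so they lift to $B_n$ by base change. A lift of the network defines smooth lifts of all $Z_u$ and $S_e$, with $\wt{Z}_u \subset \wt{S}_e$ for incident pairs. Performing Construction \ref{constr:space} over $B_n$ then gives a lift of $X$.

Conversely, let $\wt{X}$ be a lift. Roman numerals below refer to Lemma \ref{lemma:properties}. By (i) and Lemma \ref{lemma:functions}(a), each coordinate $y$ lifts to a function $\wt{y}$ on $\wt{V}_y$. By (ii) and Lemma \ref{lemma:divisors}(a), the divisors lift to closed subspaces $\wt{D}_u, \wt{E}_e \subset \wt{X}$. Fix these choices. By (iii), (iv) and Lemma \ref{lemma:functions}(b),
\[
\Oh(\wt{D}_u) = B_n\tate{\wt{z}_1, \ldots, \wt{z}_s}, \qquad \Oh(\wt{E}_e) = B_n\tate{\wt{x}_{i_1}, \ldots, \wt{x}_{i_a}}.
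\]
So there are unique restricted power series $\wt{u}_i$ and $\wt{f}_e$ over $B_n$ with
\[
\wt{x}_i = \wt{u}_i(\wt{z}) \ \text{ on } \wt{D}_u, \qquad \wt{x}_{i_0} = \wt{f}_e(\wt{x}_{i_1}, \ldots, \wt{x}_{i_a}) \ \text{ on } \wt{E}_e,
\]
and their reductions are $u_i$ and $f_e$.

Let $(u, e)$ be incident. Both equations hold on $\wt{D}_u \cap \wt{E}_e$, so on this space
\[
\wt{u}_{i_0}(\wt{z}) = \wt{f}_e\big(\wt{u}_{i_1}(\wt{z}), \ldots, \wt{u}_{i_a}(\wt{z})\big).
\]
By (v) and Lemma \ref{lemma:divisors}(b), the space $\wt{D}_u \cap \wt{E}_e$ is a lift of $D_u \cap E_e$. By (v) and Lemma \ref{lemma:functions}(b), substitution of $\wt{z}$ is injective on it. Hence $\wt{u}_{i_0} = \wt{f}_e(\wt{u}_{i_1}, \ldots, \wt{u}_{i_a})$ as power series, and we have lifted the network.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realization}]
Let $X_\Sigma$ be the space attached by Construction \ref{constr:space} to the network of Proposition \ref{prop:network}. In view of Proposition \ref{prop:space}, only the last assertion remains.

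Suppose that $\Sigma$ is overconvergent. Choose $R > 1$ such that all $f_e$ and $u_i$ converge on open polydiscs of radius $R$. Let $F_R \subset \PP^3$ be the union of the open subspaces
\[
\{\, |w_3| \le R'\max(|w_0|, |w_1|, |w_2|) \,\}, \qquad R' \in |C^\times|, \quad R' < R.
\]
It is partially proper, and the line $w_1 = w_2 = 0$ meets it in the open disc of radius $R$. Define smooth closed subspaces of $F_R^{s+m}$ by the same equations as $S_e$ and $Z_u$. In the case of a test, keep only the connected component which contains $Z_u$. By the identity theorem, the inclusions for incident pairs persist. The two blow-ups now produce a smooth space which is proper over $F_R^{s+m} \times P$, and hence partially proper. The preimage of $M$ in it is $X_\Sigma$.
\end{proof}

\subsection{Proof of the main theorem}\label{ss:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $X_k = X_{\Sigma_k}$. Theorem \ref{thm:realization} and Proposition \ref{prop:sigma} give all the claims about $X_k$.

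Write $X = X_1$. It does not lift to $B_2$, so $\ob(X) \ne 0$ by Construction \ref{constr:ob}. Let $\mathfrak{X}$ be its smooth formal model, and let $f \colon Y \to X$ be the generic fiber of the $p$-adically completed cotangent bundle of $\mathfrak{X}$. Then $Y$ is connected, quasi-compact and separated, and it has a smooth formal model. If $X$ is open in a smooth partially proper space $X'$, then $Y$ is open in the total space of the cotangent bundle of $X'$, which is again smooth and partially proper.

Let $\lambda \in H^0(Y, f^*\Omega^1_X)$ be the tautological section and $\omega \in H^0(Y, \Omega^1_Y)$ its image. Pairing with $\lambda$ gives the map $\TT_X \to f_*\Oh_Y$ which regards a vector field as a fiberwise linear function. It has an $\Oh_X$-linear retraction, namely the fiberwise derivative along the zero section. Locally on $X$, the map $f$ is the projection from a product with a closed polydisc, so $R^if_*\Oh_Y = 0$ for $i > 0$. Therefore
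\[
H^2(X, \TT_X) \longrightarrow H^2(X, f_*\Oh_Y) = H^2(Y, \Oh_Y)
\]
is injective. By Proposition \ref{prop:d2} it sends $\ob(X)$ to $\pm d_2(\omega)$. Thus $d_2(\omega) \ne 0$.
\end{proof}

\begin{cor}\label{cor:spread}
The space $X_1$ has no \'etale morphism to a proper rigid space. It is not the fiber over a $C$-point of any flat morphism of rigid spaces over a complete discretely valued subfield $K \subset C$ with perfect residue field.
\end{cor}
\begin{proof}
\'Etale morphisms lift uniquely along nilpotent thickenings (see \cite{Huber}), so the first claim follows from Theorem \ref{thm:guo}. For the second, let $\mathcal{X} \to S$ be flat over $K$ and let $\eta \in S(C)$. By generic smoothness and noetherian induction, $\eta$ factors through a smooth locally closed subspace of $S$. Since $B_2$ is a topological $K$-algebra, $\eta$ therefore lifts to a $B_2$-point of $S$. The pullback of $\mathcal{X}$ to this point is a lift of the fiber over $\eta$.
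\end{proof}

\subsection{Closing remarks}
We add some comments on the scope of the examples.
\begin{enumerate}
\item Lifts and the differential $d_2$ are compatible with restriction to open subspaces. So the partially proper spaces containing $X_1$ and $Y$ are counterexamples too.
\item The topology of $B_n$ is essential. As an abstract ring, $B_n$ is isomorphic to $C[t]/t^n$, so every rigid space lifts if we regard it merely as a ringed space.
\item By \cite[Proposition 4.3.1]{Bhatt}, lifts to $B_2$ correspond to trivializations of the Simpson gerbe, as a multiplicative gerbe, over the formal completion of the cotangent bundle. For $X_1$ there is no such trivialization.
\item The dimension of $X_1$ is very large and depends on $p$. We do not know the smallest dimension in which liftability or degeneration can fail.
\end{enumerate}

\subsection{Relation to earlier non-liftable examples}\label{ss:earlier}
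Vakil \cite{Vakil}, building on Mn\"ev's universality theorem, encodes polynomial equations in configurations of points and lines, and passes to smooth varieties by blowing up. Liedtke--Satriano \cite{LS} and Achinger--Zdanowicz \cite{AZ} use blow-ups to produce projective varieties in characteristic $p$ which do not lift. The equations in these works have finitely many scalar unknowns. Such equations over $\ZZ$ cannot obstruct lifting from $C$ to $B_n$, because $B_n \to C$ has a ring-theoretic section. Theorem \ref{thm:realization} allows unknown functions instead. This is where the space $F$ is needed: by Lemma \ref{lemma:F}, the lift of a gate cannot depend on any variables other than its inputs.

That restrictions on the variables can force formal solutions of analytic equations to diverge was discovered by Gabrielov \cite{Gabrielov}. Equation \eqref{eq:diag} exploits restrictions of this kind. The fact that $B_2$ induces a finer topology on $\overline{\QQ}_p$ than $C$ does, of which Lemma \ref{lemma:roots} is an instance, goes back to Fontaine and Colmez \cite{Fontaine}.

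An integral version of the lifting condition can fail already for smooth proper formal schemes, as Li has shown \cite{Li}. By Theorem \ref{thm:guo}, such a failure is invisible on the generic fiber.

\subsection{Relation to a question of Colmez and Nizio\l{}}\label{ss:cn}
In \cite[\S 4]{CN}, Colmez and Nizio\l{} ask whether a quasi-compact smooth dagger variety has a model which can be compactified, with boundary of codimension at least one in the special fiber. Their motivation was the $C_{\mathrm{st}}$ conjecture. That conjecture has since been disproved by Colmez, Nizio\l{} and Shao \cite{CNS}, using the Legendre family over a disc. This family is open in a projective surface, so it does not obstruct compactification.

A compactification of a formal model would embed its generic fiber into a proper rigid space. A quasi-compact open subspace of a partially proper space has a dagger structure, so Corollary \ref{cor:spread} answers the question negatively over $C$. Over a discretely valued field with perfect residue field the lifting obstruction always vanishes, and a different argument is needed. It is given in Appendix \ref{section:app}.

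\appendix

\section{A surface without a compactification}\label{section:app}

Let $K$ be any non-archimedean field. Smooth quasi-compact separated curves over $K$ embed into projective ones \cite{FM, vdP}, so the dimension in the next proposition is the smallest possible. The example adapts a phenomenon which is classical for complex surfaces, namely that a neighborhood of a rational curve of positive self-intersection need not be algebraic; see \cite{Rossi, Hitchin}.

\begin{prop}
There is a quasi-compact, separated rigid surface $S$ over $K$ which has a smooth formal model and is open in a smooth partially proper surface, but which is not isomorphic to an open subspace of any proper rigid space.
\end{prop}
\begin{proof}
For $c \in K$ with $0 < |c| < 1$, glue $\Spf \Oh_K\tate{x, y}$ and $\Spf \Oh_K\tate{x', y'}$ along the loci where $x$ and $x'$ are invertible, by
\[
x' = x^{-1} + c\, x^{-2} y^3, \qquad y' = x^{-1} y.
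\]
This map is an isomorphism because it is one modulo $c$. We obtain a smooth separated formal scheme whose special fiber is the total space of $\Oh_{\PP^1}(1)$. Let $S_c$ be its generic fiber. The equations $y = 0$ and $y' = 0$ define a curve $\Gamma \simeq \PP^1$ in $S_c$ with normal bundle of degree $1$.

Fix a pseudo-uniformizer $\varpi$, and put $c = \varpi^4$ and $S = S_c$. Rescaling $y$ and $y'$ by $\varpi$ identifies $S$ with the open subspace of $S_\varpi$ given on the two charts by $|y| \le |\varpi|$ and $|y'| \le |\varpi|$. So $S$ is open in the tube of a proper curve in the special fiber, and this tube is smooth and partially proper.

\textit{Step 1: a section which does not extend.} On the overlap of the charts we have
\[
x'/y' = 1/y + c\, x^{-1} y^2.
\]
So $1/y$ and $x'/y'$ define a section $\sigma$ of $\Oh_\Gamma(\Gamma) = \Oh_S(\Gamma)/\Oh_S$. Suppose that $\sigma$ extends to a section of $\Oh_S(\Gamma)/\Oh_S(-3\Gamma)$. Then there are $h \in K\tate{x, y}$ and $h' \in K\tate{x', y'}$ with
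\[
h(x, y) - h'(x^{-1}, x^{-1} y) \equiv c\, x^{-1} y^2 \pmod{y^3}.
\]
This is impossible, since the monomial $x^{-1} y^2$ occurs in neither series on the left.

\textit{Step 2: a compactification would be algebraic near $\Gamma$.} Suppose that $S$ is open in a proper space $\overline{S}$. Step 1 applies over every extension of $K$, so we may assume that $K$ is algebraically closed. We may also replace $\overline{S}$ by its reduced irreducible component containing $S$. The curve $\Gamma$ is proper, so it is closed in $\overline{S}$, and it is a Cartier divisor there. Let $L = \Oh_{\overline{S}}(\Gamma)$, with canonical section $s_0$, and consider the exact sequences
\[
0 \to L^{n-1} \to L^n \to \Oh_{\PP^1}(n) \to 0 \qquad (n \ge 1).
\]
The maps $H^1(\overline{S}, L^{n-1}) \to H^1(\overline{S}, L^n)$ are surjective. These groups have finite dimension by Kiehl's theorem, so the maps are bijective for large $n$. Hence $H^0(\overline{S}, L^n) \to H^0(\PP^1, \Oh(n))$ is surjective for large $n$.

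As $s_0^n$ vanishes only on $\Gamma$, the bundle $L^n$ then defines a morphism $\psi \colon \overline{S} \to \PP^N$. It embeds $\Gamma$, and $\Gamma$ is set-theoretically the preimage of a hyperplane. For large $n$, the sections in $s_0 H^0(\overline{S}, L^{n-1})$ show that the differential of $\psi$ is injective along $\Gamma$. So the fibers of the proper map $\psi$ over the classical points of $\psi(\Gamma)$ are single reduced points, and $\psi$ is a closed immersion over a neighborhood of $\psi(\Gamma)$. By Kiehl's theorem and GAGA, the image of $\psi$ is a projective surface, and it is smooth along $\psi(\Gamma)$. Resolving its singularities, we get a smooth projective surface $W \supset \Gamma$ in which $\Gamma$ has the same infinitesimal neighborhoods as in $S$.

\textit{Step 3: the contradiction.} On $W$ we have $\Gamma^2 = 1$ and $K_W \cdot \Gamma = -3$. As $\Gamma$ is nef, $K_W$ has no non-zero sections. So $H^2(W, \Oh_W) = 0$, and the Picard scheme of $W$ is smooth. The Albanese morphism contracts the rational curve $\Gamma$. Since $\Gamma^2 > 0$, the Hodge index theorem shows that this morphism is constant. It follows that $H^1(W, \Oh_W) = 0$. Hence $\sigma$ extends to a global section of $\Oh_W(\Gamma)$, which contradicts Step 1.
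\end{proof}

\end{document}
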